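\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{{\mathcal{D}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\et}{\quad\mbox{and}\quad}
\newcommand{\lambdahat}{\hat{\lambda}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ud}{\mathbf{d}}
\newcommand{\uk}{\mathbf{k}}
\newcommand{\up}{\mathbf{p}}
\newcommand{\us}{\mathbf{s}}
\newcommand{\uv}{\mathbf{v}}
\newcommand{\uw}{\mathbf{w}}
\newcommand{\ux}{\mathbf{x}}
\newcommand{\uy}{\mathbf{y}}
\newcommand{\uxi}{{\boldsymbol{\xi}}}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

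\begin{document}

\title[Uniform approximation on algebraic varieties]
{Uniform rational approximation to real points\\ on algebraic varieties of any degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11J13; Secondary 11J85, 11J87, 11J97}
\keywords{Exponents of Diophantine approximation, Roth's lemma, simultaneous
approximation, transcendence degree, Vojta's conjecture.}

\begin{abstract}
Let $Z$ be an algebraic subset of $\bP^n$ of dimension $t$ defined over $\bQ$,
and let $\lambda>0$. We construct an algebraic set $W$ with
$\dim W+1\le\kappa(t)(1+1/\lambda)$ such that no real point of $Z$ is uniformly
approximated with exponent $\lambda$ by rational points outside of $W$. The
constant $\kappa(t)$ depends neither on $n$ nor on the degree of $Z$. It is
less than $5$ for curves and it is asymptotic to $t$, while it cannot be
replaced by a number less than $t+1$. For uniform approximation, this gives
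unconditionally and asymptotically the exponent predicted by Vojta's
conjecture. It also yields lower bounds for transcendence degrees which are
linear in $n$. The proof follows Roth's method, with a zero estimate whose loss
per variable does not grow with the number of variables. In the opposite
direction, we exhibit hypersurfaces of each degree $d\ge3$ without rational
lines which have points of uniform exponent at least $1-1/d$. Thus an upper
bound of Kleinbock and Moshchevitin is nearly optimal.
\end{abstract}

\maketitle

\section{Introduction}

When the coordinates of a point $\xi$ of $\bP^n(\bR)$ are algebraic, the
theorems of Roth \cite{Roth} and Schmidt \cite{Sc} describe how well $\xi$ is
approximated by rational points, and the answer does not involve the degree of
$\xi$. When $\xi$ is only required to lie on an algebraic set $Z$ defined over
$\bQ$, the available estimates rest on Liouville's inequality or on special
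equations of $Z$, and the general ones deteriorate as the degree of $Z$ grows.
The purpose of this paper is to prove a result on uniform approximation which
holds for every $Z$ and involves only its dimension.

Let $\lambdahat(\xi)$ be the exponent of uniform rational approximation to
$\xi$, and let $\lambdahat(Z)$ be its supremum over the real points of $Z$ with
$\bQ$-linearly independent coordinates (see Section \ref{sec:results}). This
number, which lies in $[1/n,1]$, was determined by Roy for conics \cite{Roy},
and by Po\"els and Roy for all quadratic hypersurfaces \cite{PR1}. In the latter
case it is $1$ if the Witt index is at least $2$, and otherwise it is the
inverse $1/\rho_n\le(\sqrt5-1)/2$ of a Pisot number. For the curve
$(1:x:\cdots:x^n)$, Davenport and Schmidt \cite{DS} proved that
$\lambdahat(Z)\le1/\lfloor n/2\rfloor$ (see \cite{PR2} for a refinement). For
the curve $(1:x:x^3)$, there is an upper bound of Lozier and Roy \cite{LR} and a
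recent lower bound of Moshchevitin \cite{Mo}. For several classes of
hypersurfaces of degree $d$, Kleinbock and Moshchevitin \cite{KM} deduced from
the inequality of \cite{MM} an upper bound slightly larger than $1-1/d$.

Any general statement has to allow for exceptional subvarieties. For example,
on a quadric of large Witt index, the exponent $1$ is produced by the rational
points of $Z$ itself, and the bound $1/\rho_n$ is restored when these points are
discarded \cite[Theorem 2.2]{PR1}. Following that paper, we therefore consider
the exponent $\lambdahat(\xi;E)$ of uniform approximation by the points of a
subset $E$ of $\bP^n(\bQ)$. For $t\ge0$, put
\begin{equation}
\label{eq:kappa}
 \kappa(t)=\inf_{0<a,b<1}\ \frac1{ab}
   \Big(t\log\frac1{1-a}+\log\frac1{1-b}\Big).
\end{equation}
Then $\kappa(0)=1$, $\kappa(1)<5$ and
$t+1\le\kappa(t)\le t+\cO(\sqrt{t\log t})$ for $t\ge2$. The simplest form of our
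main result is the following.

\begin{theorem}
\label{intro:thm}
Let $Z$ be an algebraic subset of $\bP^n$ of dimension $t$ defined over $\bQ$,
and let $\lambda>0$. There is an algebraic subset $W$ of $\bP^n$ defined over
$\bQ$, with
\[
 \dim W+1\le\kappa(t)\Big(1+\frac1\lambda\Big),
\]
such that $\lambdahat(\xi;\bP^n(\bQ)\setminus W)<\lambda$ for every real point
$\xi$ of $Z$. For each $t$, this becomes false if $\kappa(t)$ is replaced by a
number less than $t+1$.
\end{theorem}

In particular, $W$ is a proper subset of $\bP^n$ as soon as
\begin{equation}
\label{eq:threshold}
 (n+1)\frac{\lambda}{1+\lambda}>\kappa(t).
\end{equation}
For smooth $Z$, Vojta's conjecture \cite[Conjecture 3.4.3]{Vo}, applied to the
blow-up of $\bP^n$ along $Z$ as in \cite{Si}, predicts that the rational points
$x$ at distance at most $H(x)^{-1-\lambda}$ from $Z$ are not Zariski dense when
the left hand side of \eqref{eq:threshold} exceeds $t+1$. Unconditional results
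in this direction, such as \cite{HL}, involve Seshadri constants or similar
quantities, which depend on the degree of $Z$. Theorem \ref{intro:thm} shows
that, for uniform approximation, the conjectured threshold holds up to a factor
which tends to $1$ as $t\to\infty$, whatever the degree and the singularities of
$Z$. For $t=0$, the threshold is the exponent $1/n$ of Schmidt's theorem. For
$t=1$ and $n\ge5$, we find that every curve $Z$ admits a hypersurface $W$ with
\[
 \lambdahat(\xi;\bP^n(\bQ)\setminus W)<\frac5{n-4}
 \quad\text{for all } \xi\in Z(\bR).
\]
This has the same order as the bound of Davenport and Schmidt.

The theorem may also be read as a criterion for large transcendence degree.

\begin{cor}
\label{intro:cor1}
Let $\xi=(1:\xi_1:\cdots:\xi_n)\in\bP^n(\bR)$, and let $E$ be a subset of
$\bP^n(\bQ)\setminus\{\xi\}$ which meets each hypersurface defined over $\bQ$ in
a finite set. If $\lambdahat(\xi;E)\ge\lambda>0$, then the transcendence degree
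$t$ of\/ $\bQ(\xi_1,\dots,\xi_n)$ satisfies
$\kappa(t)\ge(n+1)\lambda/(1+\lambda)$.
\end{cor}

\begin{cor}
\label{intro:cor2}
Let $\rho>1$, and let $(q_i)_{i\ge1}$ be integers greater than $1$ such that
$q_i$ divides $q_{i+1}$ and $q_{i+1}\ge q_i^\rho$ for each $i$. Put
$F(z)=\sum_{i\ge1}z^i/q_i$. If $c_1,\dots,c_n$ are multiplicatively independent
positive integers, then the transcendence degree of\/
$\bQ(F(c_1),\dots,F(c_n))$ is at least
\[
 \Big(\frac{\rho-1}{2\rho-1}-o(1)\Big)\,n \qquad (n\to\infty).
\]
\end{cor}

For sequences such as $q_i=2^{2^i}$, these numbers fall within the scope of
Mahler's method \cite{Ni}. Here, no functional equation is needed.

Theorem \ref{intro:thm} does not bound $\lambdahat(Z)$ itself, because it gives
no control on the approximations which lie on $W$. It also says nothing about
hypersurfaces. For these, our second result shows that the gap between
$(\sqrt5-1)/2$ and $1$ found in \cite{PR1} is special to degree $2$.

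\begin{theorem}
\label{intro:thm2}
Let $d\ge3$ and $r\ge1$ be integers, with $r=1$ if $d$ is odd, and let $n=rd+1$.
There is a hypersurface $Z$ of $\bP^n$ of degree $d$ defined over $\bQ$ which
contains no line defined over $\bQ$ and satisfies
\[
 1-\frac1d\le\lambdahat(Z)<1-\frac1d+\frac1{d^{\,n}}.
\]
\end{theorem}

The upper bound comes from \cite[Theorem 1a]{KM}. The lower bound is new, and
shows that this theorem of Kleinbock and Moshchevitin cannot be improved by
more than $d^{-n}$ for these values of $d$ and $n$.

In the next section we state more precise versions of Theorem \ref{intro:thm},
which measure how often good approximations can occur outside of $W$.

\section{Main result and notation}
\label{sec:results}

Fix $n\ge1$. By an \emph{algebraic set} we mean the set of zeros in
$\bP^n(\bC)$ of a family of homogeneous polynomials with rational coefficients.
Unless otherwise stated, irreducibility is understood over $\bQ$. For such a set
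$W$, we put $W(\bR)=W\cap\bP^n(\bR)$ and
\[
 E_W=\bP^n(\bQ)\setminus W.
\]
We use Euclidean norms, and write $[\ux]$ for the projective class of a non-zero
vector $\ux$. For $\xi=[\uxi]\in\bP^n(\bR)$, the distance from
$\ux\in\bR^{n+1}$ to the line $\bR\uxi$ is
$D_\xi(\ux)=\norm{\ux\wedge\uxi}/\norm{\uxi}$. For $E\subseteq\bP^n(\bQ)$ and
$X\ge1$, we set as in \cite{PR1}
\[
 \cD_\xi(X;E)=\min\{D_\xi(\ux)\,;\,\ux\in\bZ^{n+1},\ 0<\norm{\ux}\le X,\
 [\ux]\in E\},
\]
where $\min\emptyset=+\infty$. Then $\lambdahat(\xi;E)$ is the supremum of the
real numbers $\lambda$ such that $\cD_\xi(X;E)\le X^{-\lambda}$ for all large
$X$, and $\lambdahat(\xi)=\lambdahat(\xi;\bP^n(\bQ))$.

The properties of $\kappa$ quoted above are elementary. The inequality
$-\log(1-a)\ge a$ gives $\kappa(t)\ge t+1$. Letting $a\to1$ and $b\to0$ gives
$\kappa(0)=1$, and the choice $a=b=0.7$ gives $\kappa(1)<4.92$. For large $t$,
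one takes $a=\sqrt{(\log t)/t}$ and $b=1-1/\sqrt t$.

\begin{theorem}
\label{results:thm1}
Let $Z$ be an algebraic set of dimension $t$, let $\lambda>0$ and let
$0<\epsilon\le1$. There exist an algebraic set $W$ with
\[
 \dim W+1\le\kappa(t/\epsilon)(1+1/\lambda)
\]
and positive numbers $\lambda'<\lambda$, $L$ and $u_0$ with the following
property. For each $\xi\in Z(\bR)$ and each $u\ge u_0$, the set of numbers
$v\in[u,u+L]$ for which $X=\exp(e^v)$ satisfies
$\cD_\xi(X;E_W)\le X^{-\lambda'}$ has Lebesgue measure less than $\epsilon L$.
\end{theorem}

For $\epsilon=1$, this gives $\lambdahat(\xi;E_W)\le\lambda'<\lambda$, which is
the first assertion of Theorem \ref{intro:thm}. For small $\epsilon$, it says
that at most scales all good approximations to $\xi$ lie on $W$. We derive it
from the following counting statement.

\begin{theorem}
\label{results:thm2}
Let $Z$ be an algebraic set of dimension $t$. Let $\lambda>0$ and $\rho>1$ be
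real numbers and let $N\ge1$ be an integer such that
\[
 y:=(N+1)\Big(1-\frac1\rho\Big)\frac{\lambda}{1+\lambda}>1.
\]
Let $\gamma>t/(y-1-\log y)$. For each sufficiently large $A$, there exist an
algebraic set $W$ of dimension less than $N$ and a number $X_0>1$ with the
following property. If $\xi\in Z(\bR)$ and $X_1,\dots,X_m\ge X_0$ satisfy
\begin{equation}
\label{eq:scales}
 X_{i+1}\ge X_i^\rho\quad(1\le i<m) \et X_m\le X_1^A,
\end{equation}
and if $\cD_\xi(X_i;E_W)\le X_i^{-\lambda}$ for $i=1,\dots,m$, then
$m\le\gamma\log A$.
\end{theorem}

This resembles the quantitative forms of Roth's theorem (see \cite{BP}), with
$A^t$ playing the role of the degree of the algebraic number.

\begin{proof}[Deduction of Theorem \ref{results:thm1}]
Put $N=\lfloor\kappa(t/\epsilon)(1+1/\lambda)\rfloor\ge1$. Then we have
$(N+1)\lambda'/(1+\lambda')>\kappa(t/\epsilon)$ for some
$\lambda'\in(0,\lambda)$. By \eqref{eq:kappa}, there are $a,b\in(0,1)$ such that
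the numbers $\rho=1/(1-a)$ and $y=(N+1)a\lambda'/(1+\lambda')$ satisfy
\[
 by+\log(1-b)>(t/\epsilon)\log\rho.
\]
This forces $y>1$. As a function of $b$, the left hand side is maximal at
$b=1-1/y$, where it equals $y-1-\log y$. So we may choose $\gamma$ with
\[
 t/(y-1-\log y)<\gamma<\epsilon/\log\rho.
\]
Apply Theorem \ref{results:thm2} with $\lambda'$ in place of $\lambda$ and with
a large $A$. Put $L=\log A$ and choose $u_0>0$ with $\exp(e^{u_0})\ge X_0$.

The set $S\subseteq[u,u+L]$ under consideration is a finite union of closed
intervals. If it is not empty, let $v_1$ be its least element and, as long as
possible, let $v_{i+1}$ be its least element with $v_{i+1}\ge v_i+\log\rho$. This
yields numbers $v_1,\dots,v_m$ such that the intervals $[v_i,v_i+\log\rho)$ cover
$S$. Since the numbers $X_i=\exp(e^{v_i})$ satisfy \eqref{eq:scales}, the measure
of $S$ is at most $m\log\rho\le\gamma L\log\rho<\epsilon L$.
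\end{proof}

The proof of Theorem \ref{results:thm2} occupies Sections \ref{sec:zero} to
\ref{sec:outside}. Its general scheme is that of Roth and Schmidt, and the
descent on products of subvarieties is borrowed from Faltings \cite{Fa} and from
Faltings and W\"ustholz \cite{FW}. Our auxiliary polynomial vanishes to a high
index at $(\xi,\dots,\xi)$ for all $\xi\in Z$ at once. This multiplies the number
of linear conditions by about $A^t$, a quantity which is exponential in $m$. The
cost is affordable when $\rho$ is fixed as $m$ grows. However, Roth's lemma and
the product theorem require $\rho$ to tend to infinity with $m$, even in the
form given by Evertse \cite{Ev}. Section \ref{sec:zero} provides a substitute
which works for every $\rho>1$.

The two corollaries are proved in Section \ref{sec:trdeg}, the last assertion of
Theorem \ref{intro:thm} in Section \ref{sec:opt}, and Theorem \ref{intro:thm2}
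in Section \ref{sec:hyp}.

\section{A zero estimate}
\label{sec:zero}

Let $N,m\ge1$ and put $V=\bC^{N+1}$. We consider polynomials on $V^m$ in $m$
blocks of variables $\uy_i=(y_{i,0},\dots,y_{i,N})$. Fix positive integers
$d_1,\dots,d_m$. We say that a partial derivative $\partial^\alpha$, of total
order $a_i$ in the block $\uy_i$ for $i=1,\dots,m$, is \emph{admissible} if
\begin{equation}
\label{eq:adm}
 a_j+\cdots+a_m\le d_{j+1}+\cdots+d_m \qquad (1\le j\le m).
\end{equation}
In particular, this requires $a_m=0$. The idea of the next lemma is to trade
derivatives in one block for derivatives in the preceding blocks. A related use
of differentiation with respect to parameters occurs in the work of Ein,
K\"uchle and Lazarsfeld \cite{EKL}.

\begin{lemma}
\label{zero:lemma}
Let $P\in\bC[\uy_1,\dots,\uy_m]$ be non-zero, of degree at most $d_i$ in $\uy_i$
for each $i$. Let $Y$ be a closed subvariety of $V^m$, irreducible over $\bC$,
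whose projection to each of the $m$ factors is dominant. Then some admissible
derivative of $P$ does not vanish identically on $Y$.
\end{lemma}

\begin{proof}
We use induction on $m$. If $m=1$, then $Y=V$ and $P$ itself has the required
property. Suppose that $m\ge2$ and write $\uy'=(\uy_1,\dots,\uy_{m-1})$. View $P$
as a polynomial in $\uy_m$, and let $R(\uy')$ be one of its non-zero
coefficients. Apply the induction hypothesis to $R$ and to the Zariski closure of
the projection of $Y$ to the first $m-1$ factors. It provides a derivative
$\partial^\alpha$ in the variables $\uy'$, admissible for
$(d_1,\dots,d_{m-1})$, such that $\partial^\alpha R$ does not vanish identically
on $Y$. Put $Q=\partial^\alpha P$.

By generic smoothness \cite[Chapter III, Lemma 10.5]{Ha}, there is a smooth point
$(\up',\up)$ of $Y$, with $\partial^\alpha R(\up')\neq0$, at which the last
projection $Y\to V$ is a submersion. So there is a holomorphic map $\varphi$,
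from a neighbourhood of $\up$ in $V$ to $V^{m-1}$, such that $\varphi(\up)=\up'$
and $(\varphi(\uy),\uy)\in Y$ for all $\uy$ near $\up$.

Suppose that $\partial^\beta Q$ vanishes on $Y$ for each derivative
$\partial^\beta$ in the variables $\uy'$ of order $|\beta|\le d_m$. Expanding
$Q(\,\cdot\,,\uy)$ about the point $\varphi(\uy)$, we obtain
\[
 Q(\up',\uy)=\sum_{|\beta|>d_m}
  \frac{\partial^\beta Q(\varphi(\uy),\uy)}{\beta!}\,(\up'-\varphi(\uy))^\beta
  =\cO\big(\norm{\uy-\up}^{d_m+1}\big)
\]
as $\uy\to\up$. Since $Q(\up',\uy)$ is a polynomial in $\uy$ of degree at most
$d_m$, it must be zero. This is impossible, because $\partial^\alpha R(\up')$ is
one of its coefficients.

Thus $\partial^{\alpha+\beta}P$ does not vanish identically on $Y$ for some such
$\beta$. This derivative does not involve $\uy_m$ and, for $j<m$, its total order
in the blocks $\uy_j,\dots,\uy_m$ is at most $(d_{j+1}+\cdots+d_{m-1})+d_m$. So it
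is admissible.
\end{proof}

\begin{cor}
\label{zero:cor}
Let $P\in\bQ[\uy_1,\dots,\uy_m]$ be non-zero and homogeneous of degree $d_i$ in
$\uy_i$ for each $i$. There are non-zero homogeneous polynomials
$G_i\in\bQ[\uy_i]$ such that $G_1(\uy_1)\cdots G_m(\uy_m)$ vanishes at each common
zero in $V^m$ of the admissible derivatives of $P$.
\end{cor}

\begin{proof}
Let $B$ be the set of these common zeros. By the lemma, each irreducible
component of $B$ over $\bC$ fails to dominate some factor. Let $B_i$ be the
Zariski closure of the $i$-th projection of the union of the components which do
not dominate the $i$-th factor. Then $B_i\neq V$. Moreover, $B$ is stable under
multiplication of each block by a non-zero scalar and under the automorphisms of
$\bC$, and so $B_i$ has the same properties. Hence the ideal of $B_i$ is
non-zero, homogeneous and defined over $\bQ$. We take for $G_i$ any non-zero
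homogeneous element of this ideal with rational coefficients.
\end{proof}

\section{Construction of an auxiliary polynomial}
\label{sec:aux}

We keep the above notation and write $\ud=(d_1,\dots,d_m)$. For a fixed
$\sigma>0$, let $\cK$ be the set of integer points $\uk=(k_1,\dots,k_m)$ with
\[
 0\le k_i\le d_i\quad(1\le i\le m)
 \et
 \frac{k_1}{d_1}+\cdots+\frac{k_m}{d_m}\ge\sigma m.
\]
Among the monomials of multidegree $\ud$, let $p(\ud,\sigma)$ be the proportion of
those whose exponents in $y_{1,0},\dots,y_{m,0}$ form a point of $\cK$.

\begin{lemma}
\label{aux:lemma}
Suppose that $d_1,\dots,d_m\ge d_0\ge1$ and put $\delta=d_0/(d_0+N+1)$. Then, for
$0<b<1$, we have
\[
 p(\ud,\sigma)\le e^{-mJ}
 \quad\text{where}\quad
 J=b(N+1)\delta\sigma+\log(1-b).
\]
\end{lemma}

\begin{proof}
Let $k$ be the exponent of the first variable in a monomial of degree $d\ge d_0$
in $N+1$ variables, chosen uniformly at random. For $0\le j\le d$, the mean value
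of $\binom kj$ is
\[
 \binom{d+N}{N}^{-1}\sum_{k=0}^d\binom kj\binom{d-k+N-1}{N-1}
 =\binom{d+N}{N}^{-1}\binom{d+N}{N+j}
 \le\Big(\frac d{N+1}\Big)^j.
\]
So, for $u=b(N+1)/d$, the mean value of $(1+u)^k$ is at most
$\sum_{j\ge0}b^j=1/(1-b)$. Since $\log(1+u)\ge u/(1+u)\ge\delta u$, the same
bound holds for the mean value of $\exp(b(N+1)\delta k/d)$. As the $m$ blocks are
independent, Markov's inequality gives
$p(\ud,\sigma)\exp(b(N+1)\delta\sigma m)\le(1-b)^{-m}$.
\end{proof}

Let $Z$ be an algebraic set of dimension $t$, let $I(Z)$ be its ideal in
$\bQ[x_0,\dots,x_n]$, and let $\tilde Z\subseteq\bC^{n+1}$ be the cone over $Z$.
There is a constant $c_Z$ such that, for each $k\ge0$, the homogeneous part of
degree $k$ of $\bQ[x_0,\dots,x_n]/I(Z)$ has dimension at most $c_Z(k+1)^t$.

Let $\pi_1,\dots,\pi_m\colon\bC^{n+1}\to V$ be linear maps with integer
coefficients. For $\uxi\in\bC^{n+1}$, we denote by $\Delta_{\uxi,i}$ the
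derivative in the direction $\pi_i(\uxi)$ with respect to the block $\uy_i$, and
we put $\Delta_\uxi^\uk=\Delta_{\uxi,1}^{k_1}\cdots\Delta_{\uxi,m}^{k_m}$. For any
polynomial $P$, Taylor's formula reads
\begin{equation}
\label{eq:taylor}
 P\big(s_1\pi_1(\uxi)+\uv_1,\dots,s_m\pi_m(\uxi)+\uv_m\big)
 =\sum_\uk\frac{\us^\uk}{\uk!}\,(\Delta_\uxi^\uk P)(\uv_1,\dots,\uv_m).
\end{equation}

\begin{proposition}
\label{aux:prop}
Suppose that, for each $i$, the coordinate of index $0$ of $\pi_i$ does not
vanish identically on any irreducible component of $Z$. Suppose also that
\begin{equation}
\label{eq:count}
 c_Z(1+d_1+\cdots+d_m)^t\,p(\ud,\sigma)<1.
\end{equation}
Then there is a non-zero multihomogeneous polynomial
$P\in\bZ[\uy_1,\dots,\uy_m]$ of multidegree $\ud$ such that $\Delta_\uxi^\uk P$ is
the zero polynomial for each $\uxi\in\tilde Z$ and each $\uk\in\cK$.
\end{proposition}

\begin{proof}
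Let $M$ be the number of monomials of multidegree $\ud$, and let $M_\uk$ be the
number of those with exponents $\uk$ in $y_{1,0},\dots,y_{m,0}$. Treat the $M$
coefficients of $P$ as unknowns, and $\uxi$ as a vector of indeterminates. For
$\uk\in\cK$, restrict $\Delta_\uxi^\uk P$ to the subspace
$y_{1,0}=\cdots=y_{m,0}=0$. The result has multidegree $\ud-\uk$ in the remaining
variables. So it has $M_\uk$ coefficients, each of them a homogeneous polynomial
of degree $k_1+\cdots+k_m$ in $\uxi$. We require all these coefficients to belong
to $I(Z)$. This imposes at most
\[
 c_Z(1+d_1+\cdots+d_m)^t\sum_{\uk\in\cK}M_\uk<M
\]
homogeneous linear conditions over $\bQ$. Hence there is a non-zero solution $P$
with integer coefficients.

Let $\uxi$ be a point of $\tilde Z$ at which the coordinate of index $0$ of each
$\pi_i$ is non-zero. Then the formulas $\uy_i=s_i\pi_i(\uxi)+\uv_i$, with
$v_{i,0}=0$, define a linear change of coordinates on $V^m$ in which
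$\Delta_{\uxi,i}$ becomes $\partial/\partial s_i$. By \eqref{eq:taylor}, the
expression of $P$ in these coordinates involves only monomials $\us^\uk$ with
$\sum k_i/d_i<\sigma m$. So $\Delta_\uxi^\uk P=0$ for each $\uk\in\cK$. Such points
$\uxi$ are Zariski dense in $\tilde Z$, and the conclusion follows.
\end{proof}

\section{Approximation by rational points outside of $W$}
\label{sec:outside}

In this section we prove Theorem \ref{results:thm2}. With the notation of that
theorem, put $\theta=\lambda/(1+\lambda)$ and $b=1-1/y$. When $\sigma$ tends to
$(1-1/\rho)\theta$ and $d_0$ tends to infinity, the number $J$ of Lemma
\ref{aux:lemma} tends to $y-1-\log y$. We may therefore fix $\sigma>0$ and an
integer $d_0\ge1$ such that
\begin{equation}
\label{eq:param}
 \sigma<\delta(1-1/\rho)\theta \et \gamma J>t,
\end{equation}
where $\delta=d_0/(d_0+N+1)$. For $A>1$, put $m=\lfloor\gamma\log A\rfloor+1$.
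Since $e^{-mJ}\le A^{-\gamma J}$, each sufficiently large $A$ satisfies
\begin{equation}
\label{eq:A}
 c_Z(1+md_0A)^t\,e^{-mJ}<1.
\end{equation}
We fix such a number $A$, and thus also $m$.

We say that non-zero points $\ux_1,\dots,\ux_m$ of $\bZ^{n+1}$ form a
\emph{chain above $X_0$} if there exist $\xi\in Z(\bR)$ and numbers
$X_1,\dots,X_m\ge X_0$ satisfying \eqref{eq:scales} such that
\begin{equation}
\label{eq:chain}
 \norm{\ux_i}\le X_i \et D_\xi(\ux_i)\le X_i^{-\lambda} \qquad(1\le i\le m).
\end{equation}
It suffices to find $X_0>1$ and an algebraic set $W$ of dimension less than $N$
such that each chain above $X_0$ has $[\ux_i]\in W$ for some $i$. The main step
is the following.

\begin{proposition}
\label{outside:prop}
Let $U_1,\dots,U_m$ be irreducible algebraic sets of dimension at least $N$. There
exist algebraic sets $U_i'\subsetneq U_i$ and a number $X_0>1$ such that each
chain above $X_0$ with $[\ux_i]\in U_i$ for all $i$ has $[\ux_i]\in U_i'$ for at
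least one $i$.
\end{proposition}

\begin{proof}
For each $i$, choose a linear form with integer coefficients which does not
vanish identically on $U_i$ nor on any irreducible component of $Z$. The domain
$\bQ[x_0,\dots,x_n]/I(U_i)$ has transcendence degree at least $N+1$. So this form
is the first of $N+1$ linear forms with integer coefficients which are
algebraically independent modulo $I(U_i)$. Let $\pi_i\colon\bC^{n+1}\to V$ be the
map that they define.

By Lemma \ref{aux:lemma} and \eqref{eq:A}, the condition \eqref{eq:count} holds
for each integer point $\ud\in[d_0,d_0A]^m$. For each of these finitely many
points, choose a polynomial $P_\ud$ as in Proposition \ref{aux:prop}, and let
$G_{\ud,1},\dots,G_{\ud,m}$ be the polynomials attached to it by Corollary
\ref{zero:cor}. Define $U_i'$ as the set of zeros in $U_i$ of
$\prod_\ud G_{\ud,i}\circ\pi_i$. By the choice of $\pi_i$, we have
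$U_i'\neq U_i$.

Now consider a chain above some $X_0>1$ with $[\ux_i]\in U_i$ for all $i$, and let
$\xi,X_1,\dots,X_m$ be as in \eqref{eq:chain}. Put
\[
 h_i=\log X_i,\quad T=d_0h_m \et d_i=\lfloor T/h_i\rfloor \qquad(1\le i\le m).
\]
Then $d_0\le d_i\le d_0A$ and
\begin{equation}
\label{eq:dh}
 \delta T\le d_ih_i\le T \qquad(1\le i\le m).
\end{equation}
Let $Q$ be an admissible derivative of $P_\ud$, of order $a_i$ in the block
$\uy_i$. We claim that the integer
\[
 z=Q(\pi_1(\ux_1),\dots,\pi_m(\ux_m))
\]
is zero if $X_0$ is large enough, independently of the chain. By Corollary
\ref{zero:cor}, this will imply that $G_{\ud,i}(\pi_i(\ux_i))=0$ for some $i$, and
so $[\ux_i]\in U_i'$.

To prove the claim, choose a representative $\uxi\in\bR^{n+1}$ of $\xi$ of norm
$1$ and write $\ux_i=s_i\uxi+\uw_i$ with $\uw_i$ orthogonal to $\uxi$. Then
$|s_i|\le X_i$ and $\norm{\uw_i}\le X_i^{-\lambda}$. By \eqref{eq:taylor}, we have
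\[
 z=\sum_\uk\frac{\us^\uk}{\uk!}\,
   (\Delta_\uxi^\uk Q)(\pi_1(\uw_1),\dots,\pi_m(\uw_m)).
\]
Since differential operators with constant coefficients commute,
$\Delta_\uxi^\uk Q$ vanishes unless $\sum k_i/d_i<\sigma m$. When it does not
vanish, it is homogeneous of degree $d_i-a_i-k_i$ in $\uy_i$. Its coefficients are
bounded independently of the chain, because $\norm{\uxi}=1$ and $Q$ belongs to a
fixed finite set. Thus $|z|\le C\max_\uk e^{\Lambda(\uk)}$, where $C$ does not
depend on the chain, the maximum is over the points $\uk$ with
$\sum k_i/d_i<\sigma m$, and
\[
 \Lambda(\uk)=(1+\lambda)\sum_{i=1}^mk_ih_i-\lambda\sum_{i=1}^m(d_i-a_i)h_i.
\]
For these points, \eqref{eq:dh} gives $\sum k_ih_i\le\sigma mT$. On the other
hand, putting $h_0=0$ and using \eqref{eq:adm} and \eqref{eq:scales}, we find
\begin{align*}
 \sum_{i=1}^ma_ih_i
 &=\sum_{j=1}^m(h_j-h_{j-1})(a_j+\cdots+a_m)\\
 &\le\sum_{j=1}^m(h_j-h_{j-1})(d_{j+1}+\cdots+d_m)
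 =\sum_{i=2}^md_ih_{i-1}
 \le\frac1\rho\sum_{i=1}^md_ih_i.
\end{align*}
Therefore $\sum(d_i-a_i)h_i\ge(1-1/\rho)\delta mT$, and so
\[
 \Lambda(\uk)\le-(1+\lambda)\big(\delta(1-1/\rho)\theta-\sigma\big)\,mT.
\]
Since $T\ge\log X_0$, it follows from \eqref{eq:param} that $|z|<1$ when $X_0$ is
large enough. Then $z=0$, as claimed.
\end{proof}

\subsection*{Proof of Theorem \ref{results:thm2}}
We show that, for any non-empty irreducible algebraic sets $U_1,\dots,U_m$, there
exist $X_0>1$ and an algebraic set $W$ of dimension less than $N$ such that each
chain above $X_0$ with $[\ux_i]\in U_i$ for all $i$ has a point on $W$. The
theorem is the case $U_1=\cdots=U_m=\bP^n(\bC)$.

We use induction on $\dim U_1+\cdots+\dim U_m$. If some $U_i$ has dimension less
than $N$, we take $W=U_i$. Otherwise, we apply Proposition \ref{outside:prop}.
Consider the finitely many $m$-tuples obtained from $(U_1,\dots,U_m)$ by replacing
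one $U_i$ with an irreducible component of $U_i'$. The induction hypothesis
applies to each of them. We take for $W$ the union of the resulting sets, and for
$X_0$ the largest of the resulting bounds and of the bound given by the
proposition. \qed

\section{Large transcendence degree}
\label{sec:trdeg}

\begin{proof}[Proof of Corollary \ref{intro:cor1}]
The smallest algebraic set $Z$ containing $\xi$ has dimension $t$. If the
conclusion fails, then \eqref{eq:threshold} holds, and the set $W$ given by
Theorem \ref{intro:thm} is contained in a hypersurface. Then $E\cap W$ is finite
and does not contain $\xi$. So $D_\xi(\ux)$ is bounded below by a positive
constant for the non-zero integer points $\ux$ with $[\ux]\in E\cap W$. As
$\lambdahat(\xi;E)>0$, removing these points does not change the exponent. Thus
$\lambdahat(\xi;E)\le\lambdahat(\xi;E_W)<\lambda$, against the hypothesis.
\end{proof}

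\begin{proof}[Proof of Corollary \ref{intro:cor2}]
Put $\xi=(1:F(c_1):\cdots:F(c_n))$ and
\[
 \ux_i=q_i\Big(1,\ \sum_{k=1}^i\frac{c_1^k}{q_k},\ \dots,\
   \sum_{k=1}^i\frac{c_n^k}{q_k}\Big)\in\bZ^{n+1} \qquad(i\ge1).
\]
The set $E=\{[\ux_i]\,;\,i\ge1\}$ does not contain $\xi$. Since $q_i$ and
$q_i/q_{i-1}$ grow at least doubly exponentially with $i$, we have
\[
 \norm{\ux_i}\asymp q_i
 \et
 D_\xi(\ux_i)\le q_i\,q_{i+1}^{-1+o(1)}\le q_{i+1}^{-(1-1/\rho)+o(1)}.
\]
Thus $\lambdahat(\xi;E)\ge1-1/\rho$.

Let $G\in\bZ[x_0,\dots,x_n]$ be non-zero and homogeneous. We claim that
$G(\ux_i)\neq0$ for all large $i$. To show this, we may assume that $x_0$ does not
divide $G$. We have
\[
 G(\ux_i)\equiv g_i:=G(0,c_1^i,\dots,c_n^i) \pmod{q_i/q_{i-1}}.
\]
By multiplicative independence, $g_i$ is a fixed non-trivial linear combination
of the $i$-th powers of distinct positive integers. So $0<|g_i|<q_i/q_{i-1}$ for
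all large $i$, and the claim follows. Corollary \ref{intro:cor1} now gives
$\kappa(t)\ge(n+1)(\rho-1)/(2\rho-1)$ for the transcendence degree $t$, and we
conclude because $\kappa(t)\sim t$.
\end{proof}

\section{Linear subspaces over a number field}
\label{sec:opt}

The next statement shows that, for $\lambda=1/(e-1)$, the set $W$ of Theorem
\ref{intro:thm} may be forced to satisfy $\dim W+1=(t+1)(1+1/\lambda)$. This
proves the last assertion of that theorem.

\begin{proposition}
Let $t\ge0$ and $e\ge2$ be integers, and put $n=e(t+1)-1$. There is an algebraic
subset $Z$ of $\bP^n$ of dimension $t$ such that, for each algebraic set
$W\neq\bP^n(\bC)$, some $\xi\in Z(\bR)$ has $\lambdahat(\xi;E_W)\ge1/(e-1)$.
\end{proposition}

\begin{proof}
Let $K$ be a number field of degree $e$ with embeddings $\tau_1,\dots,\tau_e$ into
$\bC$, where $\tau_1$ is real. Using a basis $\omega_1,\dots,\omega_e$ of its ring
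of integers $\cO_K$, identify $\cO_K^{t+1}$ with $\bZ^{n+1}$. Then $\bC^{n+1}$ is
the direct sum of subspaces $S_1,\dots,S_e$ of dimension $t+1$, where $K$ acts on
$S_j$ through $\tau_j$. These subspaces are conjugate over $\bQ$. So the union $Z$
of their images in $\bP^n(\bC)$ is an algebraic set of dimension $t$.

Let $G$ be a non-zero homogeneous polynomial of degree $g\ge1$ which vanishes on
$W$. Choose $\uv\in\cO_K^{t+1}$ with $G(\uv)\neq0$ and write
$\uv=\uv_1+\cdots+\uv_e$ with $\uv_j\in S_j$. The vector $\uv_1$ is real and
non-zero, so $\xi=[\uv_1]\in Z(\bR)$. For $\alpha\in\cO_K$, we have
$\alpha\uv=\sum\tau_j(\alpha)\uv_j$, thus
\[
 \norm{\alpha\uv}\ll\max_{j\ge1}|\tau_j(\alpha)|
 \et
 D_\xi(\alpha\uv)\ll\max_{j\ge2}|\tau_j(\alpha)|.
\]
For each $X\ge1$, Minkowski's theorem gives a non-zero $\alpha\in\cO_K$ with
$|\tau_1(\alpha)|\le X$ and $|\tau_j(\alpha)|\ll X^{-1/(e-1)}$ for $j\ge2$. The
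polynomial $G((b_1\omega_1+\cdots+b_e\omega_e)\alpha\uv)$ in $b_1,\dots,b_e$ has
degree at most $g$, and it is non-zero because it takes the value $G(\uv)$. So it
does not vanish at all points of $\{0,\dots,g\}^e$. This yields an integer point
$\ux$ with $[\ux]\notin W$, $\norm{\ux}\ll X$ and $D_\xi(\ux)\ll X^{-1/(e-1)}$,
where the implied constants do not depend on $X$.
\end{proof}

\section{Hypersurfaces without rational lines}
\label{sec:hyp}

It remains to prove Theorem \ref{intro:thm2}. As in Khintchine's construction of
singular points \cite{Kh}, we move along a sequence of rational lines. Here these
lines do not lie on $Z$. They alternate between lines which have a contact of
order $d$ with $Z$ and lines which lead back to a rational point of $Z$.

Let $d$, $r$ and $n=rd+1$ be as in the theorem, and let $K=\bQ(\vartheta)$ where
$\vartheta^d=-2$. In the basis $1,\vartheta,\dots,\vartheta^{d-1}$, the norm
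$\Nm\colon K\to\bQ$ is a form of degree $d$ with integer coefficients, and
\begin{equation}
\label{eq:norm}
 \Nm(1-s\vartheta)=1+2s^d \qquad(s\in\bQ).
\end{equation}
Identify the ring $K^r$ with $\bQ^{rd}$ and put
$f(\uw)=\Nm(w_1)+\cdots+\Nm(w_r)$ for $\uw=(w_1,\dots,w_r)\in K^r$. The form $f$
has no non-trivial rational zero. This is clear if $r=1$. If $d$ is even, it holds
because $K$ has no real embedding, so that $\Nm$ is positive on $K^\times$. We
define $Z$ as the hypersurface of $\bP^n$ consisting of the points $(x_0:\uw:z)$
with
\[
 x_0^{d-1}z=f(\uw).
\]
Its only rational point with $x_0=0$ is $(0:0:1)$. So a line of $Z$ defined over
$\bQ$ would join this point to a point with $x_0=1$. This is impossible since, for
$x_0=1$, the equation determines $z$ in terms of $\uw$.

Since $f$ has no non-trivial rational zero, \cite[Theorem 1a]{KM} states that each
real point $\xi=(1:\uw:f(\uw))$ with linearly independent coordinates over $\bQ$
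satisfies $\lambdahat(\xi)\le H$, where $H$ is the positive root of
\[
 \psi(x):=x\sum_{k=0}^{n-1}\Big(\frac x{d-1}\Big)^k=1.
\]
We have $\psi(1-1/d)=1-d^{-n}$ and $\psi'(x)>1$ for $x>0$, so $H<1-1/d+d^{-n}$.
The following result therefore completes the proof.

\begin{proposition}
There is a point $\xi\in Z(\bR)$ with linearly independent coordinates over $\bQ$
and with $\lambdahat(\xi)\ge1-1/d$.
\end{proposition}

\begin{proof}
For $i\ge1$, put $q_i=2^{i!}$ and $R_i=q_1\cdots q_i$, so that
$R_{i-1}=q_i^{o(1)}$. Let $\vartheta_i$ be the element of $K^r$ whose component of
index $j$ is $\vartheta$ if $j\equiv i\bmod r$, and $0$ otherwise. Define
\[
 \uw_0=(1,\dots,1) \et \uw_i=\uw_{i-1}(1-\vartheta_i/q_i) \qquad(i\ge1).
\]
Then $R_i\uw_i\in\bZ^{rd}$, and $\uw_i$ converges to a point $\uw\in\bR^{rd}$ with
$\norm{\uw-\uw_i}\ll1/q_{i+1}$. By \eqref{eq:norm}, we also have
\begin{equation}
\label{eq:contact}
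 0<|f(\uw_i)-f(\uw_{i-1})|\ll q_i^{-d}.
\end{equation}
Put $\xi=(1:\uw:f(\uw))$ and consider, for $i\ge2$, the integer points
\[
 \ux_i'=R_{i-1}^dq_i\,\big(1,\uw_i,f(\uw_{i-1})\big)
 \et
 \ux_i=R_i^d\,\big(1,\uw_i,f(\uw_i)\big).
\]
They satisfy
\[
 \norm{\ux_i'}=q_i^{1+o(1)},\quad D_\xi(\ux_i')\le q_i^{1-d+o(1)},\quad
 \norm{\ux_i}=q_i^{d+o(1)},\quad D_\xi(\ux_i)\le q_{i+1}^{-1+o(1)}.
\]
If $\norm{\ux_i'}\le X<\norm{\ux_i}$, then
$D_\xi(\ux_i')\le X^{-(1-1/d)+o(1)}$. If
$\norm{\ux_i}\le X<\norm{\ux_{i+1}'}$, then $D_\xi(\ux_i)\le X^{-1+o(1)}$. Thus
$\lambdahat(\xi)\ge1-1/d$.

Finally, suppose that a linear form
$\ell=ax_0+\mu_1(w_1)+\cdots+\mu_r(w_r)+cz$ with integer coefficients vanishes at
$\xi$. Since $|\ell(\ux)|\ll D_\xi(\ux)$, the integers $\ell(\ux_i')$ and
$\ell(\ux_i)$ are zero for all large $i$. By \eqref{eq:contact}, this gives $c=0$.
Then $\mu_1(w_1)+\cdots+\mu_r(w_r)$ takes the constant value $-a$ at $\uw_i$ for
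all large $i$. Fix $j\in\{1,\dots,r\}$ and let $u_k\in K^\times$ be the $j$-th
component of $\uw_{j+kr}$. For $i=j+(k+1)r$, the only non-zero component of
$\uw_i-\uw_{i-1}$ is the $j$-th one, namely
\[
 u_{k+1}-u_k=-u_k\vartheta/q_i.
\]
So $\mu_j(u_k\vartheta)=0$ for all large $k$. Multiplying the displayed identity
by $\vartheta^l$, we deduce by induction that $\mu_j(u_k\vartheta^l)=0$ for
$l=1,\dots,d$ and all large $k$. As $u_k\vartheta,\dots,u_k\vartheta^d$ form a
basis of $K$, we get $\mu_j=0$ for each $j$, and then $a=0$. Hence the coordinates
of $\xi$ are linearly independent over $\bQ$.
\end{proof}

\end{document}
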